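\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title[Localization of Light by Dielectric Particles]{Anderson Localization of the Electromagnetic Waves in Random Clusters of Dielectric Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a lossless, non-magnetic dielectric made of independently placed particles can localize light in three dimensions. The medium is a Poisson cloud of overlapping balls made of finitely many materials. We assume that neither the vacuum nor any single material percolates, and that the permittivities are large and widely separated. On any prescribed compact interval of positive frequencies, the full Maxwell operator then has almost surely dense pure point spectrum with exponentially decaying eigenfunctions, and wave packets stay confined for all times. The medium has no periodic background and no band gap. The same conclusions hold for a statistically isotropic cluster of pairwise disjoint small balls, made of a single dielectric and filling an arbitrarily small fraction of the space. The confinement comes from the impedance mismatch between neighbouring particles. The contrasts we need are far beyond those of optical materials.
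\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Dielectric particles of high refractive index scatter light strongly and absorb very little of it. Cao, Ghandriche and Sini \cite{CGS} described the field generated by a non-periodic cluster of such particles through a point-interaction system, which they solve under a smallness condition on the coupling. Their result points to an effective medium in which light still propagates. We study the opposite regime and ask whether the multiple scattering in a random dielectric cluster can stop the propagation altogether.

This question goes back to John \cite{J84} and Anderson \cite{A85}, and it is still debated in three dimensions. The early experimental claims were later attributed to other effects, see \cite{SP}. Simulations find no localization for random point scatterers \cite{SS}. For overlapping spheres, Yamilov et al.\ \cite{Y} found localization when the spheres are perfect conductors, and none when they are dielectrics of refractive index up to $10$. More recently, localization of microwaves was observed in metal aggregates \cite{Goi}, and numerical evidence for it in dense dielectric disorder was reported in \cite{GF}.

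The closest mathematical result is due to Figotin and Klein \cite{FK}, see also \cite{CHT,KK}. They start from a periodic medium which is \emph{assumed} to have a spectral gap, perturb it at random, and prove localization near the edges of the gap. This is the scenario proposed in \cite{J87}. For scalar subwavelength resonators on a lattice, localization has been studied through the capacitance operator \cite{ADH,AFJQU}. To our knowledge, localization has not been proved for any three-dimensional dielectric without a band gap in the background. For the Anderson model no gap is needed, since large disorder suffices \cite{FS}. That argument does not carry over. In the equation $\curl\curl E=k^2\epsilon E$, a large permittivity is an attractive potential, and waves propagate in every constituent of the medium.

In this work, we prove a large disorder theorem for the Maxwell system. The following heuristic explains it. An interface of unit size between refractive indices $n_1\ll n_2$ carries about $(kn_1)^2$ channels, and each of them is transmitted with probability of order $n_1/n_2$. The total conductance is small as soon as $n_2\gg k^2n_1^3$. If no material percolates, a wave has to cross many such interfaces in order to travel far. The main difficulty is that the material with the highest index has a very large number of resonances. We show that, at most frequencies, its particles nevertheless act on the other materials as perfect conductors.

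\subsection{Main results}

Let $\epsilon\ge1$ be a bounded scalar relative permittivity on $\R^3$, and let the relative permeability be $1$. The time-harmonic Maxwell system is
\begin{equation}\label{max}
\curl E-ikH=0,\qquad \curl H+ik\,\epsilon E=0 .
\end{equation}
With $u=(\sqrt\epsilon E,H)$, it reads $\D u=ku$, where
\begin{equation}\label{D}
\D u:=\big(i\epsilon^{-1/2}\curl H,\,-i\curl E\big),\qquad E,H\in H(\curl,\R^3).
\end{equation}
The operator $\D$ is self-adjoint in $L^2(\R^3;\mathbb C^6)$, and $e^{-it\D}$ solves the time-dependent Maxwell system. We write $|x|$ for the maximum norm and $|x|_2$ for the Euclidean norm. Distances between sets and diameters are Euclidean. We set $Q_r(x):=x+(-r,r)^3$, $Q_r:=Q_r(0)$ and $\|u\|_U:=\|u\|_{L^2(U)}$.

For a stationary random $\epsilon$, we say that \emph{light is localized in the interval $I$ with rate $\gamma>0$} if the following three properties hold.
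\begin{enumerate}
\item[(a)] Almost surely, the spectrum of $\D$ in $I$ is pure point.
\item[(b)] Almost surely, every eigenfunction $\psi$ with eigenvalue in $I$ satisfies $\|\psi\|_{Q_1(x)}\le C_\psi e^{-\gamma|x|}$.
\item[(c)] For every $N>0$, we have $\displaystyle \EE\sup_{t\in\R}\big\|\,|x|^N e^{-it\D}\one_I(\D)\one_{Q_1}\big\|<\infty$.
\end{enumerate}

We now list the assumptions on the medium.

\medskip
I. \emph{Assumptions on the cluster of particles.} For $j=1,\dots,m$, the centres of the particles of the $j$-th material form a Poisson process in $\R^3$ of intensity $\nu_j>0$. These processes are independent. Each centre $z$ receives an independent radius $a$, uniformly distributed in $[1/2,1]$, and carries the particle
\[
\{x:\ ha\le|x-z|_2\le a\}.
\]
Here $h\in[0,1)$ is fixed. The particles are full balls if $h=0$ and hollow balls otherwise. We denote by $D_j$ the union of the particles of the $j$-th material, and by $D_0:=\R^3\setminus\bigcup_{j\ge1}D_j$ the vacuum.

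\medskip
II. \emph{Assumption on the densities.} No phase percolates. Precisely, there is $c>0$ such that, for $j=0,\dots,m$ and $r>0$,
\begin{equation}\label{perc}
\PP\big(\text{a component of $D_j$ of diameter at least $r$ meets }Q_1\big)\le c^{-1}e^{-cr}.
\end{equation}

III. \emph{Assumptions on the permittivity.} Fix $\kappa\ge200$. For a parameter $\eta>1$, put $\eta_j:=\eta^{\kappa^j}$, $j=0,\dots,m$. We set $\epsilon=1$ in $D_0$. Elsewhere, $\epsilon(x)=\eta_j$, where $j\geq1$ is the largest index with $x\in D_j$.

\medskip
IV. \emph{Assumption on the frequencies.} The interval $I=[k_1,k_2]$ satisfies $0<k_1<k_2<\infty$. We put $J:=[k_1/2,2k_2]$.

\begin{remark}\label{rem-perc}
Assumption II holds, for every $h$, if each $\nu_j$ is below a small absolute constant and $\sum_j\nu_j$ is above a large one. Indeed, divide $\R^3$ into cubes of side $1/4$. Such a cube meets $D_j$, $j\ge1$, with probability at most $C\nu_j$. It is covered by one of the full balls $\{|x-z|_2\le a\}$ whenever it contains a centre, and this fails with probability $\exp(-\sum_j\nu_j/64)$. A component of $D_0$ either lies inside one full ball or avoids all of them. These events have a finite range of dependence, so the usual counting of paths gives \eqref{perc}. In particular, a fixed finite number of materials is enough.
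\end{remark}

Our main result is the following.

\begin{theorem}\label{main1}
Let Assumptions I--IV hold. There are $\eta_*$ and $c>0$ such that, for every $\eta\ge\eta_*$, the spectrum of $\D$ is almost surely $\R$, and light is localized in $I$ with rate $c\log\eta$.
\end{theorem}

Neither the overlaps nor the use of several materials is essential. The second theorem concerns separated particles of one permittivity in vacuum, as in \cite{CGS}.

\begin{theorem}\label{main2}
Let $I$ satisfy Assumption IV, and let $a_0,\phi>0$. There exist $\epsilon_p>1$ and a random, locally finite family of pairwise disjoint closed balls with the following properties.
\begin{enumerate}
\item Its law is invariant under all rigid motions and has a finite range of dependence.
\item The radii are at most $a_0$, and the volume fraction is at most $\phi$.
\item If $\epsilon=\epsilon_p$ in the balls and $\epsilon=1$ outside, then the spectrum of $\D$ is almost surely $\R$, and light is localized in $I$.
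\end{enumerate}
\end{theorem}

Since the spectrum has no gap, the eigenvalues are dense in $I$. The interval $I$ is arbitrary, so the particles can be much smaller than the wavelength in vacuum. We stress the limits of these results. The contrasts are enormous, and the exponent $200$ is only what the proof gives. The balls in Theorem \ref{main2} have different sizes and form dense aggregates, far from the point-interaction regime. We prove nothing about realistic refractive indices or about Poisson clouds of identical homogeneous spheres, so there is no conflict with \cite{SS,Y}.

The new ingredients are the deterministic Propositions \ref{one} and \ref{several}. They give the decay of the resolvent at most frequencies, although the density of states is not small. We pass from most frequencies to a fixed frequency by dilating the Poisson cloud. The same device gives a Wegner estimate, so no continuous randomness of the permittivities is needed. Dilations were used for a related purpose for random Schr\"odinger operators in \cite{CHM}. The multiscale analysis is that of Fr\"ohlich--Spencer \cite{FS} and von Dreifus--Klein \cite{DK}, with the radial iteration of \cite{Ch}, and the dynamical bound follows \cite{GK}. We prove the version we need, because its dependence on the contrast matters.

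The paper is arranged as follows. Section \ref{s2} contains the preliminaries and the a-priori estimates for one and several clusters. Section \ref{s3} states the Wegner estimate and a finite-volume criterion for localization. The two theorems are proved in Section \ref{s4}. The proofs of the statements of Sections \ref{s2} and \ref{s3} are given in Sections \ref{s5} and \ref{s6}, respectively.

\section{Preliminaries and a-priori estimates}\label{s2}

\subsection{The Maxwell operator with perfectly conducting boundary}

For an open set $\Omega$, let $\D_\Omega$ be the self-adjoint operator in $L^2(\Omega;\mathbb C^6)$ given by \eqref{D} with $E\in H_0(\curl,\Omega)$ and $H\in H(\curl,\Omega)$. Functions on $\Omega$ are extended by zero. A \emph{$k$-solution} in $\Omega$ is a field $u\in L^2(\Omega;\mathbb C^6)$ which solves \eqref{max} in the sense of distributions, with no boundary condition.

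If $\chi$ is Lipschitz, then $[\D,\chi]$ is the multiplication by a matrix of norm at most $|\nabla\chi|_2$, since $\epsilon\ge1$. The usual energy estimate then shows that $e^{-it\D_\Omega}$ propagates with speed at most $1$. As in \cite{CGT}, we exploit this through functions of $\D_\Omega$ with compactly supported Fourier transform. For every $\rho>0$, there is a Schwartz function $F_\rho$ with
\begin{equation}\label{F}
\operatorname{supp}\widehat F_\rho\subset[-\rho,\rho],\qquad F_\rho(0)=0,\qquad F_\rho>0\text{ on }J .
\end{equation}
One can take $F_\rho(s)=s\,g(\beta s)$, with $g$ real, $\widehat g\in C_c^\infty$, $g(0)=1$ and $\beta$ small.

\begin{lemma}\label{reg}
Let $\Omega$ be a bounded Lipschitz open set, and let $1\le\epsilon\le\Lambda$ in $\Omega$.
\begin{enumerate}
\item The operator $\D_\Omega$ has an orthonormal basis of eigenfunctions. The number of its eigenvalues with modulus in $(0,s]$ is at most $C_\Omega\Lambda^3(1+s)^6$. If $\Omega=Q_R(x)$, this number is at most $C\Lambda^{3/2}(1+Rs)^3$, with $C$ absolute.
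\item Let $(\sqrt\epsilon E,H)$ be a normalized eigenfunction with eigenvalue $s\ne0$, and let $0<\delta<1$. Then $H$ has an extension $H^\delta\in H(\curl,\R^3)$ such that
\[
\delta^{-1/6}\|H^\delta\|_{\R^3\setminus\Omega}+\delta\,\|\curl H^\delta\|_{\R^3\setminus\Omega}\le C_\Omega\Lambda^{1/2}(1+|s|).
\]
\end{enumerate}
\end{lemma}

\subsection{Estimate for one cluster}

The next proposition says that, seen from a medium of much lower index, a cluster acts as a perfect conductor at most frequencies.

\begin{proposition}\label{one}
Fix bounded Lipschitz open sets $\Omega\subset\Omega'$, a compact set $\Gamma\supset\Omega'\setminus\Omega$ and $\rho>0$. Put $O:=\{x\in\Omega:\dist(x,\Gamma)\ge2\rho\}$. Assume that
\[
1\le\epsilon\le\eta_-\ \text{ in }\Omega,\qquad \epsilon=\eta_+:=\eta_-^\kappa\ \text{ in }\Omega'\setminus\Omega .
\]
Let $G:=(\D_\Omega-k)^{-1}$ and $G':=(\D_{\Omega'}-k)^{-1}$. For all $k\in J$ outside a set whose measure tends to $0$ as $\eta_-\to\infty$, we have
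\begin{equation}\label{one-est}
\|G\|\le\eta_-^4,\qquad \|G'\|\le\eta_+^4,\qquad \|\one_O(G'-G)\one_O\|\le\eta_-^{-16}.
\end{equation}
\end{proposition}

\subsection{Estimate for several clusters}

Fix a cube $Q=Q_L$. We say that a realization of the cloud is in \emph{general position} if the following holds at every point of $\overline Q$: the normals to the boundary spheres of the particles and to the faces of $Q$ passing through that point are linearly independent. This holds almost surely by Sard's theorem, because the centres have a joint density and the two spheres of a hollow particle are disjoint. In general position, $Q$ minus any union of particles is locally of the form $\{g_1>0,\dots,g_n>0\}$ with independent gradients. It is therefore a Lipschitz open set.

\begin{proposition}\label{several}
Fix a realization in general position. Suppose that every component of $D_0,\dots,D_m$ which meets $\overline Q$ has diameter at most $r$. Let $\epsilon$ be as in Assumption III, and let $\varphi=\varphi_\eta$ be a real Lipschitz function with $|\nabla\varphi|_2\le(\log\eta)/(r+2)$. Then
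\[
\big\|e^{\varphi}(\D_Q-k)^{-1}e^{-\varphi}\big\|\le\eta_m^9
\]
for all $k\in J$ outside a set whose measure tends to $0$ as $\eta\to\infty$.
\end{proposition}

\section{Resonant cubes and the finite-volume criterion}\label{s3}

In this section, $\epsilon$ is any stationary random permittivity with the following properties.
\begin{enumerate}
\item[(M1)] $1\le\epsilon\le\Lambda$ for a constant $\Lambda$.
\item[(M2)] The restrictions of $\epsilon$ to two sets at distance at least $4$ are independent.
\item[(M3)] There is $C_0\ge1$ such that, for $R\ge1$ and $1\le t\le2$, the laws of $\epsilon$ and of $\epsilon_t:=\epsilon(t\,\cdot)$, restricted to $Q_R$, are at distance at most $C_0R^3(t-1)$ in total variation.
\end{enumerate}

The medium of Theorem \ref{main1} satisfies (M2), and it satisfies (M3) with $C_0$ independent of $\eta$. Indeed, the pairs $(z,a)$ of the $j$-th material form a Poisson process of intensity $2\nu_j\one_{[1/2,1]}(a)\,dz\,da$. For $\epsilon_t$, this intensity becomes $2\nu_jt^4\one_{[1/2,1]}(ta)\,dz\,da$. For $z\in Q_{R+2}$, the two intensities differ by at most $CR^3(t-1)$ in $L^1$. This bounds the total variation distance between the two processes.

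We shall use (M3) together with the scaling of the Maxwell system:
\begin{equation}\label{scale}
u\text{ is a $k$-solution for }\epsilon_t\text{ in }U\iff u(\cdot/t)\text{ is a $(k/t)$-solution for }\epsilon\text{ in }tU .
\end{equation}

Let $x\in\Z^3$, and let $L,R$ be positive integers. The cube $Q_L(x)$ is \emph{$(k,\gamma)$-good} if every $k$-solution $u$ in it satisfies
\[
\|u\|_{Q_1(x)}\le e^{-\gamma L}\|u\|_{Q_L(x)} .
\]
Otherwise it is \emph{$(k,\gamma)$-bad}. It is \emph{$(k,M)$-resonant} if, for some $R\le L-2$, there is a $k$-solution $u$ in $Q_{R+2}(x)$ with
\begin{equation}\label{res}
\|u\|_{Q_R(x)}>M\|u\|_{Q_{R+2}(x)\setminus Q_R(x)} .
\end{equation}
Both notions depend only on the restriction of $\epsilon$ to $Q_L(x)$. The events built from them below are projections of Borel sets, so they are measurable once the probability space is completed.

\begin{proposition}\label{wegner}
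Assume (M1)--(M3). If $L\ge4$ and $|x-y|>3L$, then
\[
\PP\big(\exists k\in J:\ Q_L(x)\text{ and }Q_L(y)\text{ are both $(k,M)$-resonant}\big)\le C\Lambda^3L^8M^{-1/2},
\]
where $C$ depends only on $C_0$ and $J$.
\end{proposition}

\begin{proposition}\label{crit}
There is $L_*$, depending only on $C_0$ and $J$, with the following property. Assume (M1)--(M3). Let $I_0\subset J$ be a closed interval, and let $L_0$ be an integer with $L_*\le L_0\le\log\Lambda$. Put $\gamma_0:=30(\log\Lambda)/L_0$ and suppose that
\begin{equation}\label{init}
\PP\big(\exists k\in I_0:\ Q_{L_0}\text{ is $(k,\gamma_0)$-bad}\big)\le L_0^{-100}.
\end{equation}
Then light is localized in every subinterval of the interior of $I_0$, with rate $(\log\Lambda)/(2L_0)$.
\end{proposition}

The essential point is that $L_*$ does not depend on $\Lambda$. We can thus fix the cube first and let the contrast grow afterwards.

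\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{s4}

\subsection{Proof of Theorem \ref{main1}}

Almost surely, there are arbitrarily large balls free of particles. Truncated plane waves in these balls are Weyl sequences, so the spectrum of $\D$ is $\R$.

Put $\Lambda:=2\eta_m$ and $K:=80\kappa^m$. By \eqref{perc}, we can fix an integer $L\ge\max(L_*,6K)$, independent of $\eta$, such that the event
\[
\mathcal A:=\{\text{all components of $D_0,\dots,D_m$ meeting $\overline{Q_L}$ have diameter at most }L/K-2\}
\]
has probability at least $1-\frac18L^{-100}$. Let $\mu:=K(\log\eta)/L$ and $\varphi(x):=-\mu|x|$. Let $\mathcal B$ be the random set of those $k\in J$ for which $\|e^\varphi(\D_{Q_L}-k)^{-1}e^{-\varphi}\|\le\eta_m^9$ fails. By Proposition \ref{several}, its measure $|\mathcal B|$ tends to $0$ as $\eta\to\infty$, almost surely on $\mathcal A$.

Put $\delta:=\frac12\eta_m^{-9}$. If $k$ is within $\delta$ of $J\setminus\mathcal B$, a Neumann series bounds the weighted resolvent at $k$ by $2\eta_m^9$. Let $u$ be a $k$-solution in $Q_L$. Take $\chi$ compactly supported in $Q_L$, equal to $1$ on $Q_{L-1}$, with $|\nabla\chi|_2\le2$. Then $\chi u=(\D_{Q_L}-k)^{-1}[\D,\chi]u$. Since $\mu(L-3)\ge40\log\eta_m$, we obtain, for large $\eta$,
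\begin{equation}\label{decay}
\|u\|_{Q_2}\le4\eta_m^9e^{-\mu(L-3)}\|u\|_{Q_L}\le\tfrac12\Lambda^{-30}\|u\|_{Q_L}.
\end{equation}

For $k_0\in I$, let $\mathcal E(k_0)$ be the set of media which have, for some $k\in[k_0-\delta,k_0+\delta]$, a $k$-solution $u$ in $Q_L$ with
\[
\|u\|_{Q_1}>\tfrac12\Lambda^{-30}\|u\|_{Q_L}.
\]
Let $1\le t\le2$. By \eqref{scale} and \eqref{decay}, $\epsilon_t\in\mathcal E(k_0)$ implies $k_0/t\in\mathcal B$. The set of such $t$ has measure at most $C|\mathcal B|$. We average over $t\in[1,1+\tau]$, with $\tau:=L^{-103}/(8C_0)$, and use (M3):
\[
\PP(\epsilon\in\mathcal E(k_0))\le C_0L^3\tau+\frac1\tau\int_1^{1+\tau}\PP(\epsilon_t\in\mathcal E(k_0))\,dt\le\tfrac18L^{-100}+\EE\min\big(1,C|\mathcal B|/\tau\big).
\]
The right hand side does not depend on $k_0$. By dominated convergence, its upper limit as $\eta\to\infty$ is at most $\frac14L^{-100}$. Hence, for all large $\eta$,
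\begin{equation}\label{margin}
\PP(\epsilon\in\mathcal E(k_0))\le\tfrac12L^{-100}\qquad\text{for every }k_0\in I .
\end{equation}
We also take $\eta$ so large that $\log\Lambda\ge L$ and $[k_0-\delta,k_0+\delta]\subset J$. Proposition \ref{crit} then applies to $I_0=[k_0-\delta,k_0+\delta]$ with $L_0=L$. The interval $I$ is a finite disjoint union of intervals, each contained in the interior of such an $I_0$. This proves the theorem. \qed

\subsection{Proof of Theorem \ref{main2}}

We replace each particle of Theorem \ref{main1} by an aggregate of small balls with the same effective permittivity. Choose $m$ and the $\nu_j$ as in Remark \ref{rem-perc}. Choose $h$ so close to $1$ that $\frac{4\pi}3(1-h^3)\sum_j\nu_j\le\phi$. Fix $L$ and $\eta$ as in the previous proof, so that \eqref{margin} holds, and put $\epsilon_p:=\Lambda=2\eta_m$.

We use the standard properties of $H$-convergence, see \cite{Tar}. It is local. Moreover, suppose that $\epsilon^n$ $H$-converges to $\epsilon$, that $E_n\rightharpoonup E$ in $L^2$, that $\curl E_n$ is bounded in $L^2$ and that $\dv(\epsilon^nE_n)=0$. Then
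\begin{equation}\label{H}
\epsilon^nE_n\rightharpoonup\epsilon E\ \text{ in }L^2,\qquad \epsilon^n|E_n|^2\to\epsilon|E|^2\ \text{ in the sense of distributions}.
\end{equation}

\emph{Step 1: one aggregate.} We follow Hashin and Shtrikman \cite{HS}. Consider a ball of vacuum with a concentric core of permittivity $\Lambda$ and relative volume $\theta$. It does not disturb a uniform electrostatic field in a medium of permittivity
\[
1+\frac{3\theta(\Lambda-1)}{3+(1-\theta)(\Lambda-1)} .
\]
Choose $\theta=\theta_j\in(0,1)$ so that this number equals $\eta_j$. For $n\ge3$, take finitely many disjoint closed balls of radius at most $1/n$ in the shell $\{h<|x|_2<1\}$, leaving uncovered a set of measure at most $1/n$. Let $S_j^n$ be the union of their cores.

Then $1+(\Lambda-1)\one_{S^n_j}$ $H$-converges to $\eta_j$ in the shell. Indeed, fix a vector $e$. The potential which equals the coated-sphere solution in each ball, and $e\cdot x$ elsewhere, converges weakly to $e\cdot x$ in $H^1$. Up to a term supported in the uncovered set and tending to $0$ in $L^2$, its flux is divergence free and converges weakly to $\eta_je$.

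\emph{Step 2: the random cluster.} Give each particle $(z,a)$ of the $j$-th material an independent Haar distributed matrix $\mathsf O\in O(3)$, and replace it by the balls forming $z+a\mathsf OS_j^n$. Order the particles lexicographically by $(j,a)$. Delete every small ball which meets a particle of higher rank than its own. The remaining balls are pairwise disjoint. They satisfy (1), and they satisfy (2) for large $n$. Let $\epsilon^n$ equal $\Lambda$ in these balls and $1$ outside.

The value $\epsilon^n(x)$ depends only on the particles centred within distance $2$ of $x$, and the construction commutes with dilations. Hence $\epsilon^n$ satisfies (M1)--(M3) with the same $C_0$ as $\epsilon$. By locality, $\epsilon^n$ $H$-converges to $\epsilon$ almost surely.

\emph{Step 3: stability of the criterion.} Fix $k_0\in I$ and $I_0=[k_0-\delta,k_0+\delta]$. Suppose that, along a subsequence, there are $s_n\in I_0$ and $s_n$-solutions $u_n=(\sqrt{\epsilon^n}E_n,H_n)$ for $\epsilon^n$ with
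\[
\|u_n\|_{Q_L}=1,\qquad \|u_n\|_{Q_1}>\Lambda^{-30}.
\]
We may assume that $s_n\to k$ and that $E_n,H_n$ converge weakly to $E,H$. The fields $H_n$ are divergence free with bounded curl, so they converge strongly in $L^2_{\rm loc}(Q_L)$. By \eqref{H}, $u=(\sqrt\epsilon E,H)$ is a $k$-solution for $\epsilon$, and $|u_n|^2\to|u|^2$ in the sense of distributions. Thus $\|u\|_{Q_L}\le1$ and $\|u\|_{Q_1}\ge\Lambda^{-30}$, which gives $\epsilon\in\mathcal E(k_0)$.

By Fatou's lemma and \eqref{margin}, $\epsilon^n$ therefore satisfies \eqref{init} on $I_0$ for all large $n$. Only finitely many intervals $I_0$ are needed to cover $I$, so one value of $n$ works for all of them. Proposition \ref{crit} gives the localization. The spectrum is $\R$ for the same reason as before. \qed

\section{Proofs of the a-priori estimates of Section \ref{s2}}\label{s5}

\subsection{Proof of Lemma \ref{reg}}

Let $X$ be the space of fields $H\in H(\curl,\Omega)$ with $\dv H=0$ in $\Omega$ and $\nu\cdot H=0$ on $\partial\Omega$. By Costabel's theorem \cite{Co}, see also \cite[Theorem 3.47]{Mo},
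\begin{equation}\label{cost}
\|H\|_{H^{1/2}(\Omega)}\le C_\Omega\big(\|H\|_\Omega+\|\curl H\|_\Omega\big),\qquad H\in X .
\end{equation}
In a cube, we have $\|\nabla H\|_\Omega\le\|\curl H\|_\Omega$ for $H\in X$.

The nonzero spectrum of $\D_\Omega$ consists of the numbers $\pm\sqrt\lambda$, where $\lambda$ runs over the nonzero spectrum of the form $\int_\Omega\epsilon^{-1}|\curl H|^2$ on $X$. It is discrete by \eqref{cost}. On the span of the eigenfunctions of this form with $\lambda\le s^2$, we have $\|\curl H\|_\Omega\le\Lambda^{1/2}s\|H\|_\Omega$. Approximation by piecewise constant fields shows that a space on which $\|H\|_{H^{1/2}}\le S\|H\|_\Omega$ has dimension at most $C_\Omega(1+S)^6$. Likewise, a space on which $\|\nabla H\|_{Q_R}\le S\|H\|_{Q_R}$ has dimension at most $C(1+RS)^3$. This proves (1).

In (2), the field $H=\curl E/(is)$ belongs to $X$. By \eqref{cost} and the embedding $H^{1/2}\subset L^3$, its norms in $H(\curl,\Omega)$ and in $L^3(\Omega)$ are at most $C_\Omega\Lambda^{1/2}(1+|s|)$. Near the boundary, pull $H$ back, as a one-form, by the reflection across a local Lipschitz graph. A partition of unity gives an extension $\widetilde H$ with the same bounds in $H(\curl,\R^3)$ and $L^3(\R^3)$. Put
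\[
H^\delta:=\big(1-\dist(\cdot,\Omega)/\delta\big)_+\,\widetilde H .
\]
Outside $\Omega$, this field is supported in a layer of measure at most $C_\Omega\delta$. H\"older's inequality gives the bound on $H^\delta$, and the product rule gives the bound on $\curl H^\delta$. \qed

\subsection{Proof of Proposition \ref{one}}

The constants below depend on $\Omega,\Omega',\rho,J$ and $\kappa$, but not on $\eta_-$. By Lemma \ref{reg}(1), we can remove from $J$ a set of measure at most $C/\eta_-$ so that
\begin{equation}\label{gap}
\dist(k,\sigma(\D_\Omega))\ge\eta_-^{-4},\qquad \dist(k,\sigma(\D_{\Omega'}))\ge\eta_+^{-4}.
\end{equation}
This gives the first two bounds in \eqref{one-est}.

\emph{Step 1: two small operators which do not depend on $k$.} Let $F=F_\rho$ be as in \eqref{F}. Let $\psi_n=(\sqrt\epsilon E_n,H_n)$ be orthonormal eigenfunctions of $\D_\Omega$ spanning the complement of its kernel, with eigenvalues $s_n$. Take $\delta:=\eta_+^{-3/7}$ in Lemma \ref{reg}(2). Define $T_0,T_1:L^2(\Omega)\to L^2(\Omega'\setminus\Omega)$ to be zero on the kernel, and
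\[
T_0\psi_n:=F(s_n)\,(0,H_n^\delta),\qquad T_1\psi_n:=F(s_n)\,\big(i\eta_+^{-1/2}\curl H_n^\delta,\,0\big).
\]
We have $\delta^{1/3}=\eta_+^{-1}\delta^{-2}=\eta_+^{-1/7}$. Since $F$ decays rapidly, Lemma \ref{reg} bounds the Hilbert--Schmidt norms:
\begin{equation}\label{HS}
W:=\|T_0\|_{HS}^2+\|T_1\|_{HS}^2\le C\eta_+^{-1/7}\eta_-\sum_nF(s_n)^2(1+|s_n|)^2\le C\eta_-^4\eta_+^{-1/7}.
\end{equation}

\emph{Step 2: extension of a solution into the cluster.} Let $f\in L^2(O)$ and $u:=Gf$. Duhamel's formula gives
\[
e^{-it\D_\Omega}u-e^{-itk}u=-i\int_0^te^{-i(t-s)k}e^{-is\D_\Omega}f\,ds .
\]
For $|t|\le\rho$, the right hand side vanishes at distance less than $\rho$ from $\Gamma$. Integrating against $\widehat F$, we find that $u=F(k)^{-1}F(\D_\Omega)u$ in this neighbourhood of $\Gamma$. Define
\[
\widetilde u:=u+F(k)^{-1}T_0u,\qquad r_f:=F(k)^{-1}(T_1-kT_0)u .
\]
We claim that $\widetilde u$ is in the domain of $\D_{\Omega'}$ and that
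\begin{equation}\label{quasi}
(\D_{\Omega'}-k)\widetilde u=f+r_f .
\end{equation}
The electric field of $\widetilde u$ is the extension by zero of a field in $H_0(\curl,\Omega)$, so it belongs to $H_0(\curl,\Omega')$. The magnetic field of $\widetilde u$ is the sum of two terms. The first comes from $u-F(k)^{-1}F(\D_\Omega)u$. It vanishes near $\Gamma$, so it belongs to $H(\curl,\Omega')$. The second is $F(k)^{-1}\sum_nF(s_n)\langle\psi_n,u\rangle H_n^\delta$, which converges in $H(\curl,\R^3)$; here we use $F(0)=0$. Computing separately in $\Omega$ and in $\Omega'\setminus\Omega$ gives \eqref{quasi}.

\emph{Step 3: a quadratic identity.} Let $g\in L^2(O)$ and $v:=Gg$, and define $\widetilde v$ and $r_g$ in the same way. By \eqref{quasi}, $G'f=\widetilde u-G'r_f$ and $G'g=\widetilde v-G'r_g$. Since $\langle g,\widetilde u\rangle=\langle g,Gf\rangle$ and $G'$ is self-adjoint,
\begin{equation}\label{quad}
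\langle g,(G'-G)f\rangle=-\langle\widetilde v,r_f\rangle+\langle r_g,G'r_f\rangle .
\end{equation}
On $\Omega'\setminus\Omega$ we have $\widetilde v=F(k)^{-1}T_0v$. Hence the first term on the right is at most $CW\|u\|\,\|v\|$ in modulus.

For the second term, let $\psi'_n$ be an orthonormal eigenbasis of $\D_{\Omega'}$, kernel included, with eigenvalues $s_n'$. Put $w_n:=\|T_0^*\psi_n'\|^2+\|T_1^*\psi_n'\|^2$, so that $\sum_nw_n=W$. Then
\[
|\langle r_g,G'r_f\rangle|\le C\,\Theta(k)\,\|u\|\,\|v\|,\qquad \Theta(k):=\sum_n\frac{w_n}{|s_n'-k|}.
\]
The weights $w_n$ do not depend on $k$. So the integral of $\Theta$ over the frequencies $k\in J$ satisfying \eqref{gap} is at most $CW\log\eta_+$. After removing a further set of measure at most $C/\log\eta_+$, we have $\Theta(k)\le W(\log\eta_+)^2$. Finally, $\|u\|\,\|v\|\le\eta_-^8\|f\|\,\|g\|$. By \eqref{HS} and \eqref{quad},
\[
\|\one_O(G'-G)\one_O\|\le C\eta_-^{12}\,\eta_+^{-1/7}(\log\eta_+)^2 .
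\]
Since $\kappa/7>28$, this is at most $\eta_-^{-16}$ for large $\eta_-$. \qed

\subsection{Proof of Proposition \ref{several}}

We keep only the finitely many particles which meet $\overline Q$. Put
\[
\Omega_j:=Q\setminus\bigcup_{i>j}D_i,\qquad G_j:=(\D_{\Omega_j}-k)^{-1},\qquad j=0,\dots,m .
\]
Thus $G_j$ describes the medium in which the materials above the $j$-th one are perfect conductors, and $\Omega_m=Q$. In $\Omega_j$ we have $\epsilon\le\eta_j$. For an operator $T$, write $\|T\|_\varphi:=\|e^\varphi Te^{-\varphi}\|$. We prove by induction that
\begin{equation}\label{ind}
\|G_j\|_\varphi\le\eta_j^9
\end{equation}
for all $k\in J$ outside a set whose measure tends to $0$. The constants may depend on the realization, but not on $\eta$. We shall use repeatedly that $\varphi$ oscillates by at most $\log\eta$ on any set of diameter at most $r+2$.

For $j=0$, Lemma \ref{reg}(1) gives $\|G_0\|\le\eta^4$ outside a set of measure $C/\eta$. The operator $G_0$ is a direct sum over the components of $\Omega_0$, whose diameters are at most $r$. Hence $\|G_0\|_\varphi\le\eta^5$.

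Let $j\ge1$, and let $\Gamma$ run over the components of $D_j$. Denote by $\Gamma^s$ the open $s$-neighbourhood of $\Gamma$. Choose $\rho\le1/4$ so that the sets $\Gamma^{5\rho}$ are disjoint. Put
\[
\Omega^\Gamma:=\Omega_j\setminus(D_j\setminus\Gamma),\qquad G^\Gamma:=(\D_{\Omega^\Gamma}-k)^{-1}.
\]
The set $\Omega^\Gamma$ is Lipschitz. It coincides with $\Omega_j$ in $\Gamma^{5\rho}$, and with $\Omega_{j-1}$ outside $\Gamma$. Proposition \ref{one} applies to each pair $\Omega_{j-1}\subset\Omega^\Gamma$, with $\eta_-=\eta_{j-1}$ and $\eta_+=\eta_j$. We take $k$ outside the finitely many exceptional sets, and such that \eqref{ind} holds for $j-1$.

Let $\chi_\Gamma$ and $\chi'_\Gamma$ be smooth cut-off functions with values in $[0,1]$. The first equals $1$ on $\Gamma^{2\rho}$ and is supported in $\Gamma^{3\rho}$. The second equals $1$ on $\Gamma^{3\rho}$ and is supported in $\Gamma^{4\rho}$. Let $\mathcal H$ be the space of sources in $L^2(\Omega_j)$ which vanish on every $\Gamma^{3\rho}$.

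\emph{Step 1: sources away from the clusters.} For $f\in\mathcal H$, put $u:=G_{j-1}f$ and $s_\Gamma:=[\D,\chi_\Gamma]u$, and define
\[
Pf:=\Big(1-\sum_\Gamma\chi_\Gamma\Big)u+\sum_\Gamma\chi_\Gamma'\,G^\Gamma s_\Gamma .
\]
This field is in the domain of $\D_{\Omega_j}$, and
\[
(\D_{\Omega_j}-k)Pf=f+Rf,\qquad Rf:=\sum_\Gamma[\D,\chi'_\Gamma]\,G^\Gamma s_\Gamma\in\mathcal H .
\]
Since $\chi_\Gamma f=0$, we have $G_{j-1}s_\Gamma=\chi_\Gamma u$, which vanishes wherever $\nabla\chi_\Gamma'\ne0$. We can therefore replace $G^\Gamma$ by $G^\Gamma-G_{j-1}$ in the definition of $R$. Both $s_\Gamma$ and $\nabla\chi'_\Gamma$ vanish in $\Gamma^{2\rho}$, so the last bound in \eqref{one-est} applies. The sets $\Gamma^{4\rho}$ are disjoint and have diameter at most $r+2$. Thus, for large $\eta$,
\[
\|R\|_\varphi\le C\eta\,\eta_{j-1}^{-16}\|G_{j-1}\|_\varphi\le\tfrac12,\qquad \|P\|_\varphi\le C\eta\,\eta_j^4\,\eta_{j-1}^9 .
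\]
It follows that $P(1+R)^{-1}$ is a right inverse of $\D_{\Omega_j}-k$ on $\mathcal H$.

\emph{Step 2: general sources.} For $f\in L^2(\Omega_j)$, put
\[
P_0f:=\sum_\Gamma\chi'_\Gamma\,G^\Gamma\one_{\Gamma^{3\rho}}f,\qquad R_0f:=f-(\D_{\Omega_j}-k)P_0f .
\]
Then $R_0f\in\mathcal H$, and $\|P_0\|_\varphi+\|R_0\|_\varphi\le C\eta\,\eta_j^4$. The self-adjoint operator $\D_{\Omega_j}-k$ is therefore onto, hence invertible, and
\[
G_j=P_0+P(1+R)^{-1}R_0 .
\]
We conclude that $\|G_j\|_\varphi\le C\eta^2\eta_{j-1}^9\eta_j^8\le\eta_j^9$ for large $\eta$. This proves \eqref{ind}, and the case $j=m$ is the proposition. \qed

\section{Derivation of the estimates stated in Section \ref{s3}}\label{s6}

\subsection{Proof of Proposition \ref{wegner}}

We may assume that $M\ge CL^2$ with a large $C$, since otherwise the bound is trivial. Suppose that $u$ satisfies \eqref{res}. Take $\chi$ compactly supported in $Q_{R+1}(x)$, equal to $1$ on $Q_R(x)$, with $|\nabla\chi|_2\le2$. Then $\|(\D-k)\chi u\|\le(2/M)\|\chi u\|$. Hence
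\begin{equation}\label{near}
\dist\big(k,\sigma(\D_{Q_r(x)})\big)\le2/M\qquad\text{for every }r\in[R+1,R+2].
\end{equation}

Fix the radii $R$ and $R'$ at which \eqref{res} holds for $x$ and $y$. There are at most $L^2$ choices. By stationarity, we take $x=0$. By (M2), we may condition on the medium in $Q_L(y)$. By \eqref{near}, $k$ is within $2/M$ of an eigenvalue $k'$ of $\D_{Q_{R'+2}(y)}$. By Lemma \ref{reg}(1), there are at most $N:=C\Lambda^{3/2}L^3$ such eigenvalues near $J$.

Fix one of them. Let $\mathcal E$ be the set of media for which \eqref{res} holds at $x=0$, with radius $R$, for some $k$ with $|k-k'|\le2/M$. Put $\tau:=M^{-1/2}\le1/L$, and suppose that $\epsilon_t\in\mathcal E$ for some $t\in[1,1+\tau]$. We apply \eqref{near} to $\epsilon_t$, with $r=(R+2)/t$. By scaling, the spectrum for $\epsilon_t$ in $Q_r$ is $t$ times the spectrum for $\epsilon$ in $Q_{R+2}$. So $|k'-ts|\le4/M$ for an eigenvalue $s$ of the undilated operator $\D_{Q_{R+2}}$.

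These eigenvalues do not depend on $t$. Those which can occur lie in a fixed compact subset of $(0,\infty)$, and there are at most $CN$ of them. The set of $t$ with $\epsilon_t\in\mathcal E$ has therefore measure at most $CN/M$. By (M3),
\[
\PP(\epsilon\in\mathcal E)\le C_0L^3\tau+\frac{CN}{M\tau}\le C\Lambda^{3/2}L^3M^{-1/2}.
\]
Summing over $k'$, $R$ and $R'$ proves the proposition. \qed

\subsection{Proof of Proposition \ref{crit}}

Define
\begin{gather*}
L_{n+1}:=\lceil L_n^{3/2}\rceil,\qquad M_n:=\Lambda^6e^{2\sqrt{L_n}},\\
\gamma_{n+1}:=\big(1-23L_n^{-1/2}\big)\gamma_n-\frac{6\log\Lambda}{L_n}-3L_n^{-1/2}.
\end{gather*}
For $L_*$ large, we have $\prod_n(1-23L_n^{-1/2})\ge\frac12$, $\sum_nL_n^{-1}\le2/L_0$ and $\sum_n3L_n^{-1/2}\le1$. Since $\log\Lambda\ge L_0$, it follows that
\[
\gamma_n\ge\frac{3\log\Lambda}{L_0}-1\ge\gamma:=\frac{2\log\Lambda}{L_0}\ge2\qquad\text{for all }n .
\]
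Let
\[
p_n:=\sup_{|x-y|>3L_n}\PP\big(\exists k\in I_0:\ Q_{L_n}(x)\text{ and }Q_{L_n}(y)\text{ are both $(k,\gamma_n)$-bad}\big).
\]

\emph{Step 1: from one scale to the next.} Write $\ell=L_n$ and $L=L_{n+1}$, and fix $k$. Call $w\in\Z^3$ a bad centre if $Q_\ell(w)\subset Q_L(x)$ and $Q_\ell(w)$ is $(k,\gamma_n)$-bad. Suppose that $Q_L(x)$ is not $(k,M_n)$-resonant, and that there are no four bad centres $w_i$ with $|w_i-w_{i'}|>3\ell$ for $i\neq i'$. We claim that $Q_L(x)$ is $(k,\gamma_{n+1})$-good.

All the bad centres lie within $3\ell$ of at most three points. So $|w-x|$ takes at most $20\ell$ values on them. Let $u$ be a $k$-solution in $Q_L(x)$, and put $v(R):=\|u\|_{Q_R(x)}$. Up to a null set, the shell $Q_{R+2}(x)\setminus Q_R(x)$ is covered by the cubes $Q_1(w)$ with $|w-x|=R+1$. If none of these $w$ is a bad centre and $R+\ell+1\le L$, non-resonance gives
\[
v(R)\le M_n(3L)^3e^{-\gamma_n\ell}\,v(R+\ell+1).
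\]
For the other values of $R$, we only use $v(R)\le v(R+1)$. Starting from $R=1$, we can apply the displayed inequality at least $(L-22\ell)/(\ell+1)$ times. For $L_*$ large, $\log(27L^3M_n)\le6\log\Lambda+3\sqrt\ell$. Hence $v(1)\le e^{-\gamma_{n+1}L}v(L)$, as claimed.

\emph{Step 2: the probabilities.} Suppose that two cubes of scale $L$, with $|x-y|>3L$, are bad at the same frequency. By Step 1, either both are resonant at that frequency, or one of them contains four separated bad centres. Four such centres form two pairs, and the corresponding events are independent by (M2). With Proposition \ref{wegner}, we obtain
\[
p_{n+1}\le2(2L+1)^{12}p_n^2+C\Lambda^3L^8M_n^{-1/2}\le C\ell^{18}p_n^2+C\ell^{12}e^{-\sqrt\ell},
\]
where $C$ depends only on $C_0$ and $J$. We deduce that
\begin{equation}\label{pn}
p_n\le L_n^{-q_n},\qquad q_n:=100\cdot(1.1)^n .
\end{equation}
For $n=0$, this is \eqref{init}. For the induction step, take $L_*$ so large that $L\le\ell^{1.6}$. Then $L^{-q_{n+1}}\ge\ell^{-1.76q_n}$. On the other hand, $2q_n-18\ge1.82q_n$ and $q_n\le100\log\ell$. So both terms in the recursion are at most $\frac12L^{-q_{n+1}}$, if $L_*$ is large.

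\emph{Step 3: properties (c) and (a).} In this step, the constants may depend on $\Lambda$. Let $F=F_{1/2}$ be as in \eqref{F}, and let $\Omega\supset Q_2(w)$ be a cube or $\R^3$. By the finite speed of propagation,
\[
F(\D_\Omega)\one_{Q_1(w)}=F(\D_{Q_2(w)})\one_{Q_1(w)} .
\]
Lemma \ref{reg}(1) then gives
\begin{equation}\label{trace}
\|\one_J(\D_\Omega)\one_{Q_1(w)}\|_{HS}\le C .
\end{equation}

Let $x,y\in\Z^3$ with $|x-y|>3L_0$, and let $n$ be the largest index with $3L_n<|x-y|$. Then $L_n\ge c|x-y|^{2/3}$. For a large cube $\Omega$, let $\psi_i$ be orthonormal eigenfunctions of $\D_\Omega$ spanning the range of $\one_{I_0}(\D_\Omega)$, and put
\[
S_\Omega:=\sum_i\|\psi_i\|_{Q_1(x)}\|\psi_i\|_{Q_1(y)} .
\]
By \eqref{trace}, $S_\Omega\le C$. Outside an event of probability at most $p_n$, one of the cubes $Q_{L_n}(x)$, $Q_{L_n}(y)$ is good at each frequency in $I_0$. In that case, the Cauchy--Schwarz inequality and \eqref{trace} give $S_\Omega\le CL_n^{3/2}e^{-\gamma L_n}$. By \eqref{pn}, $\EE S_\Omega\le C_N|x-y|^{-N}$ for every $N$, uniformly in $\Omega$.

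If $|f|\le1$ and $f$ vanishes outside $I_0$, then $\|\one_{Q_1(x)}f(\D_\Omega)\one_{Q_1(y)}\|\le S_\Omega$. The compactly supported fields in the domain of $\D$ form a core, so $\D_\Omega\oplus0\to\D$ in the strong resolvent sense as $\Omega$ increases to $\R^3$. By Fatou's lemma,
\[
\EE\sup_f\big\|\one_{Q_1(x)}f(\D)\one_{Q_1(y)}\big\|\le C_N(1+|x-y|)^{-N}.
\]
Here the supremum is first over the continuous $f$ with $|f|\le1$ supported in $I_0$. By taking strong limits, it extends to the Borel $f$ with $|f|\le1$ which vanish outside the interior of $I_0$.

Let $I'$ be a subinterval of this interior. Taking $f(s)=e^{-its}\one_{I'}(s)$ and summing over $x$ gives (c), also with $Q_1(y)$ in place of $Q_1$. By \eqref{trace}, $\one_{Q_R}\one_{I'}(\D)$ is compact for every $R$. So, almost surely, each vector $\one_{I'}(\D)\one_{Q_1(y)}v$ has a precompact orbit under $e^{-it\D}$. By the RAGE theorem, it lies in the pure point subspace. These vectors span the range of $\one_{I'}(\D)$, which proves (a).

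\emph{Step 4: property (b).} By \eqref{pn}, $\sum_nL_{n+1}^3p_n<\infty$. By the Borel--Cantelli lemma, the following holds almost surely for every $x_0\in\Z^3$ and all large $n$. If $k\in I_0$ and $Q_{L_n}(x_0)$ is $(k,\gamma_n)$-bad, then $Q_{L_n}(w)$ is $(k,\gamma_n)$-good whenever $3L_n<|w-x_0|\le9L_{n+1}$.

Let $\psi$ be a normalized eigenfunction with eigenvalue $k\in I_0$, and choose $x_0$ with $\|\psi\|_{Q_1(x_0)}>0$. Then $Q_{L_n}(x_0)$ is bad for all large $n$. So, for large $n$ and all $w$ as above,
\[
\|\psi\|_{Q_1(w)}\le(2L_n+1)^3e^{-\gamma L_n}\max_{|w'-w|\le L_n}\|\psi\|_{Q_1(w')}\le e^{-3\gamma L_n/4}\max_{|w'-w|\le L_n}\|\psi\|_{Q_1(w')} .
\]
Let $6L_n<|y-x_0|\le6L_{n+1}$. Starting from $w=y$, we can iterate this inequality $\lfloor|y-x_0|/(2L_n)\rfloor\ge|y-x_0|/(3L_n)$ times. Hence $\|\psi\|_{Q_1(y)}\le e^{-\gamma|y-x_0|/4}$ for all $y$ far enough from $x_0$. This is (b) with rate $\gamma/4=(\log\Lambda)/(2L_0)$. \qed

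\end{document}
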